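\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\vv}{\mathbf v}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Len}{\operatorname{Length}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\begin{center}
{\LARGE\bf Closed positive currents as limits of pseudoholomorphic\\[1mm] curves on almost complex four-manifolds}\\[4mm]
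Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Résumé.} Sur toute variété presque complexe compacte de dimension réelle quatre, les courants positifs fermés de type $(1,1)$ sont exactement les limites de courbes pseudo-holomorphes normalisées dont le bord devient négligeable. Il en résulte que l'existence d'une forme symplectique dominant la structure presque complexe équivaut à une inégalité isopérimétrique pour ces courbes.

\medskip
\noindent{\bf Abstract.} Let $(X,J)$ be a closed almost complex manifold of real dimension four. The basic closed positive $(1,1)$-currents on $X$ are the currents of integration over $J$-holomorphic curves. On a projective surface, the approximation theorem of Lelong and Demailly says that they generate all the others, subject to a cohomological condition. Its proof uses holomorphic sections, which a general $J$ does not have, even locally.

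We prove, with no hypothesis on $J$, that every closed positive $(1,1)$-current is a weak limit of currents $\lambda_k[C_k]$, where the $C_k$ are compact $J$-holomorphic curves and $\lambda_k\Len(\partial C_k)\to0$ (Theorem \ref{main}). This gives a converse to the area estimate on which Gromov's theory rests: $J$ is tamed by a symplectic form if and only if the area of its curves is bounded linearly by their periods and the length of their boundary (Theorem \ref{iso}). If $J$ is compatible with a rational symplectic form, the approximating curves can be taken closed exactly when the class of the current lies in the real Néron--Severi space (Theorem \ref{closed}).

The first step of the proof is a regularization of closed positive currents, with loss of positivity bounded by the Lelong numbers (Theorem \ref{reg}). It establishes, for closed currents in dimension four, the kind of extension of Demailly's regularization that Pali proposed in \cite{Pa}. We then make $X$ symplectic outside a thin set. There we deform Donaldson's asymptotically holomorphic surfaces into $J$-holomorphic curves, by homogenizing their Cauchy--Riemann operators.

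\tableofcontents

\section{Preliminaries}

Throughout, $(X,J)$ is a closed connected smooth almost complex manifold of real dimension four. We fix a Hermitian metric $g$, whose form $\omega=g(J\cdot,\cdot)$ need not be closed. Forms and currents are real, and bivectors are identified with $2$-forms. We write $\ell=\ell(x,y)$ for the distance, and $\cP$ for Levi-Civita transport from $y$ to a nearby point $x$. The positive constants $c,C$ may change from line to line.

Let $E$ be the rank two bundle of real forms of type $(2,0)+(0,2)$, and $\pi_E$ the orthogonal projection onto it. The bundle of self-dual forms is $\R\omega\oplus E$. Let $\PP$ be the bundle of complex lines, written as unit bivectors $\tau=e\wedge Je$. The self-dual part of such a $\tau$ is $\omega/2$. A unit simple bivector killed by $\pi_E$ lies in $\pm\PP$. A $2$-form \emph{tames} $J$ if it is positive on $\PP$, and is \emph{compatible} if it is also of type $(1,1)$. With $d^c=\frac i2(\bar\partial-\partial)$, the operator $f\mapsto\pi_Edd^cf$ has order one, since it is the torsion of $J$ applied to $df$ \cite[\S4]{Pa}.

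\begin{defi}
A \emph{compact $J$-curve} $C$ is a $J$-holomorphic map to $X$ from a compact Riemann surface, possibly disconnected and possibly with boundary, smooth up to the boundary. It is \emph{closed} if the boundary is empty. Its area, its boundary length and its current $[C]$ are counted with multiplicity.
\end{defi}

For positive currents on almost complex manifolds we refer to \cite[\S3]{Pa}. Diagonalizing its matrix of coefficients, we can write a positive $(1,1)$-current as
\[
\langle T,\phi\rangle=\int_XT\wedge\phi=\int_\PP\phi(\tau)\,d\vv(y,\tau)
\]
with a positive measure $\vv$. The projection $m$ of $\vv$ to $X$ is the mass measure, and $\|T\|=m(X)=\langle T,\omega\rangle$. The weak topology is metrizable on sets of locally bounded mass, which justifies the diagonal arguments below.

Suppose that $T$ is closed. For a vector field $Y$, the form $\nabla_Y\omega$ lies in $E$. Testing $T$ on $d(i_Y\omega)$ therefore gives
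\begin{equation}\label{var}
\int\operatorname{div}_\tau Y\,d\vv=\int(i_Yd\omega)(\tau)\,d\vv .
\end{equation}
Thus $\vv$ is a varifold with bounded mean curvature, and the monotonicity formula applies \cite[\S\S17, 40]{Si}. For small $t$, the function $\nu(x,t)=e^{Ct}m(\overline B(x,t))/\pi t^2$ is nondecreasing in $t$, upper semicontinuous in $x$, and at most $C\|T\|$. Its limit $\nu(x)$ as $t\to0$ is the \emph{Lelong number}. The same formula gives
\begin{equation}\label{mono}
\int_{\ell(x,y)<t}\ell^{-2}\,|(\nabla_y\ell)^\perp|^2\,d\vv(y,\tau)\le C\|T\|,
\end{equation}
where $\perp$ denotes the component normal to $\tau$.

The next theorem assumes in \cite{RT} that compatible symplectic forms exist locally. In dimension four they always do \cite{Lej}.

\begin{theo}[Rivière--Tian]\label{RT}
A closed integer rectifiable $2$-current on $X$ whose oriented tangent planes lie in $\PP$ is the current of a closed $J$-curve.
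\end{theo}

The operator $P=\pi_Edd^*$ on sections of $E$ is self-adjoint with principal symbol $\frac12|\cdot|^2$, and $\langle P\phi,\phi\rangle=\|d\phi\|_{L^2}^2$; see \cite{Lej,DLZ,OA}. Its kernel is the finite-dimensional space $\cH$ of closed sections of $E$. By Aronszajn's unique continuation theorem, an element of $\cH$ that vanishes on a nonempty open set is zero. Let $\mathcal G$ be the Green operator of $P$, and put
\[
\cK=d^*\mathcal G\pi_E,\qquad \Pi\gamma=\gamma-d\cK\gamma .
\]
The operator $\cK$ is pseudodifferential of order $-1$. \emph{If $\int\gamma\wedge h=0$ for all $h\in\cH$, then $\Pi\gamma$ has type $(1,1)$.} We estimate the correction with the following standard lemma.

\begin{lem}\label{pdo}
Let $A$ be a pseudodifferential operator of order $-l$, with $l\in\{0,1\}$. Let $y\in X$ and $0<s\le1$. Suppose that $|\nabla^jf|\le s^{-j}(1+\ell(\cdot,y)/s)^{-5}$ for $j\le6$; if $l=1$, only $j=0$ is needed. Then $|Af|\le Cs^4(s+\ell(\cdot,y))^{l-4}$.
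\end{lem}

\begin{proof}
Off the diagonal the kernel of $A$ is $O(\ell^{l-4})$. For $l=1$, integrate this bound. For $l=0$, estimate $Af(x)$ by splitting $f$ with a cutoff adapted to $B(x,s)$. The outer piece is handled by the kernel bound. The Fourier transform of the inner piece has $L^1$ norm at most $C(1+\ell(x,y)/s)^{-5}$, and the symbol of $A$ is bounded.
\end{proof}

\section{Regularization of closed positive currents with control of the loss of positivity}

On a compact complex manifold, Demailly \cite{De2} approximates a closed positive current by smooth closed forms whose negative part is governed by the Lelong numbers. Pali \cite[\S5]{Pa} proposed to carry this method over to almost complex manifolds. The conjecture on plurisubharmonic functions that motivated him was proved by Harvey and Lawson \cite{HL}, and such functions were regularized in \cite{HLP}. These results concern the currents $i\partial\bar\partial u$, which in general are not closed. Closed currents on tamed four-manifolds are studied in the appendices of \cite{TWZZ}, which we do not use. The following theorem holds for every $J$.

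\begin{theo}\label{reg}
Let $T$ be a closed positive $(1,1)$-current on $X$. There are smooth closed $(1,1)$-forms $T_r$, cohomologous to $T$ and converging weakly to $T$ as $r\to0$, such that
\[
T_r\ge-C\bigl(\nu(\cdot,\sqrt r)+r^{1/4}\|T\|\bigr)\,\omega .
\]
The constant $C$ depends only on $(X,J,g)$.
\end{theo}

We smooth $T$ by the heat flow and restore its type with $\Pi$. At scale $s$ the correction can be as large as $1/s$. However, it is exact, and this makes it linear in an angle in which the main term is quadratic. Averaging over the scales with a slowly decreasing weight then allows us to complete the square. The identity \eqref{angle} below is used in an integrated form in \cite{OA}; here we need a pointwise estimate.

\begin{proof}
{\bf The heat flow.} Let $H_s=e^{-s^2\Delta}$ act on $2$-forms, for $0<s\le s_0$ with $s_0$ small and fixed. The form $H_sT(x)=\int H_s(x,y)(*\tau)\,d\vv$ is closed and cohomologous to $T$. In particular it annihilates $\cH$, so $\Pi H_sT$ is a closed $(1,1)$-form.

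By \cite[Theorem 2.30]{BGV}, up to a remainder of any prescribed order in $s$ in any prescribed $C^j$ norm,
\begin{equation}\label{heat}
H_s(x,y)=s^{-4}e^{-\ell^2/4s^2}\,\Psi(x,y,s^2).
\end{equation}
Here $\Psi$ is smooth and supported near the diagonal. Moreover $\Psi(x,y,0)$ is a nonnegative multiple of $\cP$, and the factor is positive for $\ell\le s_0$.

Fix $(x,\xi)\in\PP$. For $(y,\tau)\in\PP$ with $y$ near $x$, put $a=|\xi-\cP\tau|$. Splitting into self-dual and anti-self-dual parts gives
\begin{equation}\label{angle}
\langle\xi,*\cP\tau\rangle=\tfrac12a^2-\tfrac14|\omega_x-\cP\omega_y|^2\ge\tfrac12a^2-C\ell^2 .
\end{equation}
With $\Lambda_s(x)=\int s(s+\ell)^{-3}dm(y)$, we obtain
\begin{equation}\label{lower}
H_sT(\xi)\ge cs^{-4}\int_{\ell\le s}a^2\,d\vv-C\Lambda_s(x).
\end{equation}
The quadratic growth of $m$ gives $\Lambda_s\le C\|T\|$.

\smallskip\noindent
{\bf The correction.} Since $H_s$ commutes with $*$, we have
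\[
b_s:=\cK H_sT=\int k_s(\cdot,y)\,dm(y),\qquad k_s(\cdot,y)=\cK e_s(\cdot,y),\qquad e_s(x,y)=\tfrac12\pi_EH_s(x,y)\omega_y .
\]
The leading amplitude of $e_s$ vanishes on the diagonal, so $|\nabla_x^je_s|\le Cs^{-3-j}(1+\ell/s)^{-5}$ for $j\le6$.

For a smooth vector field $Y$, let $D_Y$ be the sum of the derivatives along $Y$ in $x$ and in $y$. This operator is tangent to the diagonal. Hence $D_Y\ell^2=O(\ell^2)$, and \eqref{heat} gives $|D_Ye_s|\le Cs^{-3}(1+\ell/s)^{-5}$. Also $D_Yk_s=[\nabla_Y,\cK]e_s+\cK D_Ye_s$, where the commutator has order $-1$. Lemma \ref{pdo} now yields
\begin{equation}\label{kernel}
|k_s|+|D_Yk_s|\le Cs(s+\ell)^{-3},\qquad |\nabla_xk_s|+|\nabla_yk_s|\le Cs(s+\ell)^{-4}.
\end{equation}
The bound on $\nabla_yk_s$ follows from those on $\nabla_xk_s$ and $D_Yk_s$.

Write $\xi=e_1\wedge e_2$ with $e_1,e_2$ orthonormal, so that $db_s(\xi)=(\nabla_{e_1}b_s)(e_2)-(\nabla_{e_2}b_s)(e_1)$. We treat the first term; the second is similar. Extend $e_1$ to a vector field $Y$ and $e_2^\flat$ to a $1$-form $\theta$, with uniformly bounded derivatives. Put $\kappa(y)=k_s(x,y)(e_2)$. By \eqref{kernel},
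\[
(\nabla_{e_1}b_s)(e_2)=-\int Y\kappa\,dm+O(\Lambda_s).
\]
For $y$ near $x$ we have $|Y\kappa-(d\kappa\wedge\theta)(\tau)|\le C(a+\ell)|d\kappa|$. Since $T$ is closed,
\[
\int(d\kappa\wedge\theta)(\tau)\,d\vv=-\int\kappa\,d\theta(\tau)\,d\vv=O(\Lambda_s).
\]
The region $\ell>s_0/4$ contributes $O(\Lambda_s)$ to all these integrals. Therefore
\begin{equation}\label{corr}
|db_s(\xi)|\le C\int_{\ell\le s_0/4}s(s+\ell)^{-4}a\,d\vv+C\Lambda_s(x).
\end{equation}

\smallskip\noindent
{\bf Averaging over the scales.} For $r\le s_0/4$ define
\[
T_r=c_r\int_r^{s_0}\Pi H_sT\;r^{1/2}s^{-3/2}\,ds ,
\]
where $c_r\to\frac12$ makes the total weight one. The weight concentrates at $s=0$, so $T_r\to\Pi T=T$. Put $\rho=r+\ell$ and $L_r(x)=r^{1/2}\int\rho^{-5/2}dm$. Integrate \eqref{lower} and \eqref{corr} against the weight, keeping only $s\in[\rho,2\rho]$ in the positive term. This gives
\[
T_r(\xi)\ge r^{1/2}\int_{\ell\le s_0/4}\bigl(c\rho^{-9/2}a^2-C\rho^{-7/2}a\bigr)d\vv-CL_r(x)\ge-C'L_r(x).
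\]
Finally, $L_r(x)=\frac52r^{1/2}\int_0^\infty(r+t)^{-7/2}m(\overline B(x,t))\,dt$. Splitting this integral at $t=\sqrt r$ and using monotonicity, we get $L_r\le C(\nu(\cdot,\sqrt r)+r^{1/4}\|T\|)$.
\end{proof}

Some loss is unavoidable along a curve of negative self-intersection. We now show that curves are the only obstruction. The closedness of $\mathbf 1_{\{\nu>0\}}T$, and its proof by a cutoff in the density, come from \cite{OA}. We apply that method to arbitrary functions of $\nu$.

\begin{lem}\label{split}
Let $T$ be a closed positive $(1,1)$-current. Then $\mathbf 1_{\{\nu>0\}}T$ is a limit in mass of positive multiples of currents of closed $J$-curves. The current $R=\mathbf 1_{\{\nu=0\}}T$ is closed. For each $\delta>0$, the compact set where its Lelong number is at least $\delta$ has zero two-dimensional Hausdorff measure.
\end{lem}

\begin{proof}
The number $\langle T,H_sT\rangle$ is cohomological. Integrating \eqref{lower} therefore gives
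\begin{equation}\label{ang2}
\iint_{\ell\le s}a^2\,d\vv\,d\vv\le Cs^4 .
\end{equation}
Let $\kappa=\chi(\ell^2/s^2)$, where $\chi\ge0$ is smooth, vanishes on $[1,\infty)$ and satisfies $\pi\int_0^1\chi=1$. The smooth functions $\nu_s(x)=s^{-2}\int\kappa\,dm(y)$ converge pointwise and boundedly to $\nu$.

Let $e$ be a unit vector in a line $\xi\in\PP_x$, and $Y$ its radial parallel extension. The first variation of length gives $d\nu_s(e)=-s^{-2}\int\langle Y,\nabla_y\kappa\rangle\,dm$. Apply \eqref{var} to $\kappa Y$ to eliminate the part of $Y$ tangent to $\tau$. Since $|Y^\perp|\le a$ and $|\nabla Y|\le C\ell$, we find
\[
|d\nu_s(e)|\le Cs^{-2}\int_{\ell\le s}\bigl(s^{-1}a\,|(\nabla_y\ell)^\perp|+a+s\bigr)\,d\vv .
\]
By \eqref{mono} and dominated convergence, $\iint_{\ell\le s}|(\nabla_y\ell)^\perp|^2d\vv\,d\vv=o(s^2)$. With \eqref{ang2} and the Cauchy--Schwarz inequality, this shows that $\int|d\nu_s|_\xi|\,d\vv(x,\xi)\to0$. For smooth $\psi$, the current $d(\psi(\nu_s)T)=\psi'(\nu_s)\,d\nu_s\wedge T$ thus tends to zero. Hence $\psi(\nu)T$ is closed, and the same holds for bounded pointwise limits of such $\psi$.

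In particular $T^t=\nu^{-1}\mathbf 1_{\{\nu\ge t\}}T$ is closed and positive for $t>0$. By Lebesgue differentiation its density equals one almost everywhere for its mass measure. Allard's rectifiability theorem \cite[42.4]{Si} states that a varifold with locally bounded first variation and almost everywhere positive density is rectifiable. So $T^t$ is rectifiable with multiplicity one, and it is a closed $J$-curve by Theorem \ref{RT}. The finite sums
\[
\frac1N\sum_{j\ge1}T^{j/N}=\frac{\lfloor N\nu\rfloor}{N\nu}\,\mathbf 1_{\{\nu>0\}}T
\]
converge in mass to $\mathbf 1_{\{\nu>0\}}T$. It follows that $R$ is closed.

The set where $R$ has density at least $\delta$ lies in $\{\nu>0\}$, so it carries no mass of $R$. The density theorem \cite[3.2]{Si} shows that its two-dimensional Hausdorff measure is zero.
\end{proof}

The next lemma is taken from \cite[\S3]{OA}, and is based on Chirka's function $\log|z|+A|z|$. We include the proof.

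\begin{lem}\label{bump}
For $x\in X$ and small $t>0$ there is a smooth exact $(1,1)$-form $\Theta_{x,t}\ge(t^{-2}\mathbf 1_{B(x,t)}-C)\,\omega$. These forms are uniformly bounded as distributions.
\end{lem}

\begin{proof}
Put $\varrho=(t^2+\ell(x,\cdot)^2)^{1/2}$, and let $\chi$ be a cutoff around $x$ of fixed size. Since $\pi_Edd^c$ has order one, the $j$-th derivatives of $\pi_Edd^c(\chi\log\varrho)$ and $\pi_Edd^c(\chi\varrho)$ are $O(\varrho^{-1-j})$ and $O(\varrho^{-j})$. By a dyadic decomposition and Lemma \ref{pdo}, the images of these forms under $d\cK$ are $O(\varrho^{-1})$ and $O(1+|\log\varrho|)$.

For the constant structure $J(x)$ in normal coordinates, the Levi forms of $\log\varrho$ and $\varrho$ are at least $ct^2\varrho^{-4}$ and $c\varrho^{-1}$. Passing to $J$ changes them by $O(\varrho^{-1})$ and $O(1)$. For a large fixed $A$ we conclude that
\[
\Pi dd^c\bigl(\chi(\log\varrho+A\varrho)\bigr)\ge(ct^2\varrho^{-4}-C)\,\omega .
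\]
Take a fixed multiple of this form. The potentials are bounded in $L^1$.
\end{proof}

\begin{coro}\label{res}
The current $R$ of Lemma \ref{split} is a weak limit of smooth closed $(1,1)$-forms $R_j\ge-\omega/j$ cohomologous to $R$.
\end{coro}

\begin{proof}
Let $\nu_R$ denote the Lelong functions of $R$, and fix $\delta>0$. Cover $\{\nu_R\ge\delta\}$ by finitely many open balls $B(x_i,t_i)$ with $\sum t_i^2\le\delta$. By Dini's argument, $\nu_R(\cdot,\sqrt r)<\delta$ outside these balls for small $r$. Inside them it is bounded independently of $\delta$. Add $C\sum t_i^2\Theta_{x_i,t_i}$ to the regularization of $R$ given by Theorem \ref{reg}. For small $r$ the result is at least $-C'\delta\omega$. The added term tends weakly to zero with $\delta$.
\end{proof}

\section{$J$-holomorphic discs attached to tori and symplectic forms outside a thin set}

To absorb the loss $\omega/j$ we need a closed positive definite form, and $X$ may have none. We construct one outside a set that a given current hardly meets. Producing symplectic forms by averaging curves goes back to Gromov \cite[2.4.A$'$]{Gr}; see also Taubes \cite{Ta}. We write $Z_\rho$ for the open $\rho$-neighbourhood of a set $Z$.

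\begin{prop}\label{thin}
Let $m$ be a finite measure on $X$. There is a constant $C$ such that, for every small $\rho>0$, one can find a finite union of tori $Z\subset X$ with $m(Z_{3\rho})\le C\rho^2$, and a compatible symplectic form $\omega_Z$ on a neighbourhood of $X\setminus Z_{\rho/2}$.
\end{prop}

\begin{proof}
{\bf The discs.} Near a given point, choose coordinates in which $J(0)$ is standard, and dilate them. The equation of $J$-holomorphic discs becomes
\[
f_{\bar\zeta}+q(f)f_\zeta=0,
\]
with $q$ as small as we wish in $C^3$ on the ball of radius $3$ \cite[\S2]{Pa}. For small $v\in\C^2$, consider on $C^{1,1/2}(\overline{\mathbb D},\C^2)$ the map
\[
f\longmapsto\Bigl(f_{\bar\zeta}+q(f)f_\zeta,\ \bigl(|f_j-v_j|^2-1\bigr)_{j=1,2}\big|_{\partial\mathbb D},\ f(0),\ \operatorname{Im}f_\zeta(0)\Bigr).
\]
For $q=0$ and $v=0$, its differential at $f(\zeta)=(\zeta,\zeta)$ is an isomorphism. Indeed, the scalar Riemann--Hilbert problem that prescribes $V_{\bar\zeta}$ and the boundary values of $\operatorname{Re}(\bar\zeta V)$ is always solvable. Its homogeneous solutions are $\alpha+i\beta\zeta-\bar\alpha\zeta^2$, with $\alpha\in\C$ and $\beta\in\R$.

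By the implicit function theorem, for all small $p$ and $v$ there is a $J$-holomorphic disc near $(\zeta,\zeta)$, with centre $p$ and boundary on the torus $(\partial\mathbb D)^2+v$. Cover $X$ by finitely many of the resulting open sets of centres. In each chart, the average over $v$ of the $m$-measure of the $3\rho$-neighbourhood of the torus is $O(\rho^2)$, by Fubini's theorem. Choose in each chart a $v$ that does no worse than this average. Let $Z$ be the union of the chosen tori.

\smallskip\noindent
{\bf The form.} Let $p\notin Z_{\rho/2}$, and let $f$ be one of these discs, with centre $p$ and boundary on $Z$. Let $\mathcal C$ be the Cauchy--Green operator, normalized to vanish at $0$. As in \cite[\S2]{Pa}, the map $\mathcal N(f)=f+\mathcal C(q(f)f_\zeta)$ is close to the identity, together with its differential. It identifies $J$-holomorphic discs with holomorphic ones. For small $a,b\in\C^2$, put
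\[
f_{a,b}=\mathcal N^{-1}\bigl(\mathcal N(f)+a+b\zeta\bigr).
\]
These discs have boundary in $Z_{\rho/4}$. The evaluation map $(\zeta,a,b)\mapsto f_{a,b}(\zeta)$ is smooth for $|\zeta|<1$. It is a submersion, because its derivative in $a$ is close to the identity.

Average the currents $[f_{a,b}]$ against a smooth nonnegative function of $(a,b)$ that has small support and is positive at $0$. By fibre integration, the average is a smooth closed semipositive $(1,1)$-form on $X\setminus\overline{Z_{\rho/4}}$. The discs $f_{0,b}$ pass through $p$ in more than one complex direction, so this form is positive definite at $p$. A finite sum of such forms gives $\omega_Z$.
\end{proof}

\section{Equidistribution of $J$-holomorphic curves towards a compatible symplectic form}

Donaldson \cite{Do} constructed symplectic surfaces whose normalized currents converge to a given integral symplectic form. They supply examples of closed positive currents in \cite[\S3.2]{Pa}, but only after $J$ has been changed. We need curves for the given $J$.

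\begin{prop}\label{curves}
Let $U_0\Subset U\subset X$ be open, and let $\Omega$ be a compatible symplectic form on $U$. Suppose either that $U\ne X$ (the open case), or that $U_0=U=X$ and $[\Omega]$ is rational (the closed case). Then $\Omega$ is, on $U_0$, a weak limit of currents $\lambda_k[C_k]$, where $\lambda_k>0$ and $C_k$ is a $J$-holomorphic curve properly embedded in $U_0$.
\end{prop}

We begin with a reduction. In the open case, shrink $U$ so that $\overline U\neq X$ is a manifold with boundary near which $\Omega$ is defined. Every class of $H^2(\overline U,\R)$ then has a representative of type $(1,1)$. To see this, extend a closed representative to a smooth form on $X$. By unique continuation it can be modified outside $\overline U$ so as to annihilate $\cH$. Now apply $\Pi$. Consequently $\Omega$ is a smooth limit of compatible forms with rational class.

In both cases we may thus assume, after scaling, that $[\Omega]$ is integral. In this section we choose $g$ so that $\omega=\Omega$ on $U$. Fix open sets $U_0\Subset U_1\Subset U_2\Subset U$, all equal to $X$ in the closed case. Estimates are made near $\overline{U_2}$ for large $k$, with constants independent of $k$.

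\subsection{Donaldson's surfaces at their natural scale}

Let $L$ be a Hermitian line bundle on $\overline U$ with curvature $-2\pi i\omega$, and put $\e=k^{-1/2}$. We use Donaldson's theorem in the form of \cite[Theorem 1.1]{Au}, which allows a boundary and bounds all derivatives.

\begin{theo}[Donaldson, Auroux]\label{DA}
There are $\eta>0$ and, for large $k$, sections $\sigma$ of $L^k$ such that $|\nabla^j\sigma|+|\nabla^j\bar\partial\sigma|\le C_j\e^{-j}$ for all $j\ge0$, and such that $\nabla\sigma$ has a right inverse of norm at most $\e/\eta$ wherever $|\sigma|\le\eta$.
\end{theo}

Let $\Sigma=\sigma^{-1}(0)$, with area element $dA$ and unit tangent bivector $\tau=e_1\wedge e_2$. Put $\mu=\e^2dA$. In the metric $\e^{-2}g$, the surface $\Sigma$ has a tubular neighbourhood of fixed radius, and its second fundamental form is bounded with all its derivatives. Moreover
\begin{equation}\label{basic}
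|\pi_E\tau|+\e|\nabla\pi_E\tau|\le C\e,\qquad \mu(B(x,r))\le Cr^4\ \ (r\ge\e),\qquad \int_{B(x,\e)}|\sigma|^{-1}dV\le C\e^4 .
\end{equation}
Give $E$ the projection $\nabla$ of the Levi-Civita connection, and write $|u|_1=|u|+|\nabla u|$. For sections defined only on $\Sigma$, the derivative is tangential.

\begin{lem}\label{PL}
For a $2$-form $\phi$ with compact support in $U_2$,
\begin{equation}\label{PL1}
\Bigl|\e^2\int_\Sigma\phi-\int\omega\wedge\phi\Bigr|\le C\e\int|\sigma|^{-1}|d\phi|\,dV .
\end{equation}
In particular $\e^2[\Sigma]\to\omega$ and $\mu\to2\,dV$ on $U_2$. If $\phi$ is a section of $E$, then
\begin{equation}\label{PL2}
\Bigl|\int_\Sigma\phi\Bigr|\le C\int|\sigma|^{-1}|\phi|_1\,dV .
\end{equation}
\end{lem}

\begin{proof}
Write $\nabla\sigma/\sigma=d\log|\sigma|+2\pi i\vartheta$. Then $d\vartheta=[\Sigma]-k\omega$ and $|\vartheta|\le C\e^{-1}|\sigma|^{-1}$, which gives \eqref{PL1}. Since $\bar\partial\sigma$ is bounded, $\vartheta=\pi^{-1}d^c\log|\sigma|+O(|\sigma|^{-1})$. If $\phi$ is a section of $E$, then $\omega\wedge\phi=0$. Because $\pi_Edd^c$ has order one,
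\[
\Bigl|\int dd^c\log|\sigma|\wedge\phi\Bigr|\le C\int\bigl|\log|\sigma|\bigr|\,|\phi|_1\,dV .
\]
This proves \eqref{PL2}.
\end{proof}

\begin{lem}\label{conn}
There are $M,M'\ge1$ such that every ball $B(x,M\e)$ meets $\Sigma$, and any two points of $\Sigma\cap B(x,4M\e)$ are joined in $\Sigma$ by a path of length at most $M'\e$.
\end{lem}

\begin{proof}
Rescale by $\e^{-1}$ around any sequence of points, in radial gauge. A subsequence of the sections converges smoothly on compact sets to $\sigma_\infty=fe^{-\pi|z|^2/2}$, with $f$ entire on $\C^2$. The limit satisfies the rescaled bounds of Theorem \ref{DA}, and the surfaces converge smoothly to $S=f^{-1}(0)$. By compactness it suffices to show that each such $S$ is nonempty and connected.

Where $0<|\sigma_\infty|<\eta$ we have $|\nabla|\sigma_\infty||\ge\eta$. Following the gradient, we see that such a point lies within $|\sigma_\infty|/\eta$ of $S$. If $S$ were empty, $\log|f|$ would be harmonic, and the spherical means of $\log|\sigma_\infty|$ would tend to $-\infty$. This is a contradiction, so $S\neq\emptyset$.

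For connectedness we use the Morse-theoretic proof of Lefschetz's theorem. Suppose that $S$ is the disjoint union of nonempty closed sets $S_1,S_2$. The uniform tubular neighbourhood keeps them a positive distance apart. Let
\[
h=\log|\sigma_\infty|+\tfrac\pi4|z|^2+l(z),
\]
where the real linear function $l$ is chosen so that $h$ is Morse off $S$. The Levi form of $h$ is negative definite, so every critical point has index at least two.

On $\{h\le t\}$ we have $|\sigma_\infty|\le Ce^{t-|z|^2/2}$. Hence, on this set, $|\nabla h|\ge\eta|\sigma_\infty|^{-1}-C(1+|z|)\to\infty$ as $|z|\to\infty$. The Palais--Smale condition thus holds between any two finite levels. Raising the level only attaches cells of dimension at least two, and so never joins components.

For $t$ very negative, $\{h\le t\}$ lies in a thin neighbourhood of $S$, so $S_1$ and $S_2$ lie in different components. For $t$ large it contains a segment from $S_1$ to $S_2$. This is a contradiction.
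\end{proof}

We can now extend sections $u$ of $E|_\Sigma$ to the ambient manifold. Fix a smooth $\beta\ge0$, equal to $1$ on $[0,2M]$ and to $0$ beyond $3M$, and put
\[
\hat u(x)=\frac{\int\beta(\ell/\e)\,\pi_E\cP u(y)\,d\mu(y)}{\int\beta(\ell/\e)\,d\mu(y)} .
\]
The denominator is at least $c\e^4$. Work in a fixed smooth local frame of $E$. Apply Poincaré's inequality on the chains of discs of radius $c\e$ provided by Lemma \ref{conn}. For $p=1,2$ there is then a constant vector $u_0$ with
\[
\int_{B(x,4M\e)}|u-u_0|^pd\mu\le C\e^p\int_{B(x,C\e)}|u|_1^p\,d\mu .
\]
In this frame $\pi_E\cP=\mathrm{Id}+O(\e)$, with bounded derivatives. It follows that
\[
\sup_{B(x,\e)}|\hat u|_1^p+\e^{-4-p}\int_{B(x,\e)}|u-\hat u|^pd\mu\le C\e^{-4}\int_{B(x,C\e)}|u|_1^p\,d\mu .
\]
Let $D$ be a Borel set and $D'$ its $C\e$-neighbourhood. Summing over a covering of $D$ with bounded overlap, and using \eqref{basic}, we get
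\begin{gather}
\int_D|\sigma|^{-1}|\hat u|_1\,dV+\e^{-1}\int_D|u-\hat u|\,d\mu\le C\int_{D'}|u|_1\,d\mu,\label{ext1}\\
\int_D|\hat u|_1^2\,dV\le C\int_{D'}|u|_1^2\,d\mu.\label{ext2}
\end{gather}
For any smooth ambient section $\psi$ of $E$ we get in the same way
\begin{equation}\label{ext3}
\int_D|u-\psi|^2d\mu\le C\int_{D'}\bigl(|\hat u-\psi|^2+\e^2\|\psi\|_{C^1}^2\bigr)dV+C\e^2\int_{D'}|u|_1^2\,d\mu .
\end{equation}

\subsection{Homogenization of the linearized operator}

Let $\tilde u$ be the extension of $u$ to the tubular neighbourhood that is $\nabla$-parallel along normal geodesics. Define a normal field $Gu$ on $\Sigma$ by
\[
\langle Gu,V\rangle=d\tilde u(V,e_1,e_2).
\]
It is linear in $(u,\nabla u)$, with coefficients that are fixed smooth functions of the point and of $\tau$. Its formal adjoint $G^*$ will be the linearized Cauchy--Riemann operator.

Let $Iu=u(J\cdot,\cdot)$. This is a parallel orthogonal complex structure on $E$. Since $e_2=Je_1+O(\e)$, we have for unit normal $V$
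\[
\langle Gu,V\rangle=(I\nabla_{e_1}u-\nabla_{e_2}u)(e_1,V)+O(\e|\nabla u|+|u|).
\]
So $G$ is uniformly elliptic. By Stokes' theorem, the cross term in $\int|I\nabla_{e_1}u-\nabla_{e_2}u|^2d\mu$ involves only the curvature of $E$, which is bounded. Hence, for $u$ with compact support,
\begin{equation}\label{garding}
\int|u|_1^2\,d\mu\le C\int\bigl(|Gu|^2+|u|^2\bigr)d\mu .
\end{equation}
The next lemma says that the operator $G^*G$ on the surface homogenizes to the operator $P$ on the four-manifold.

\begin{lem}\label{hom}
Let $\phi$ be a smooth ambient section of $E$ with compact support $D\subset U_2$. Then
\[
\Bigl|\int\langle Gu,G\phi\rangle\,d\mu-\int\langle d\hat u,d\phi\rangle\,dV\Bigr|\le C\e\|\phi\|_{C^2}\int_{D'}|u|_1\,d\mu .
\]
\end{lem}

\begin{proof}
Write $\approx$ for equality up to the stated error. Define a vector field $W$ by $d\phi=\omega\wedge W^\flat$. For unit normal $V$,
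\[
d(\phi-\tilde\phi)(V,e_1,e_2)=(\nabla_V\phi)(\tau)=O(\e|\phi|_1).
\]
Since $\omega(V,e_i)=O(\e)$, this gives $G\phi=W^\perp+O(\e|\phi|_1)$. Therefore
\[
\int\langle Gu,G\phi\rangle\,d\mu\approx\e^2\int_\Sigma i_Wd\tilde u=\e^2\int_\Sigma\mathcal L_W\tilde u .
\]
The operator $A=\mathcal L_W-\nabla_W$, from sections of $E$ to $2$-forms, has order zero. In coordinates,
\[
A\psi=\sum_j\bigl(dW^j\wedge i_{\partial_j}\psi+W^j\Gamma_j\psi\bigr)
\]
with fixed smooth $\Gamma_j$. No second derivative of $W$ occurs in $d(A\psi)$. Thus $|A\psi|\le C\|W\|_{C^1}|\psi|$ and $|d(A\psi)|\le C\|W\|_{C^1}|\psi|_1$.

The form $\nabla_W\tilde u$ lies in $E$, so its value on $\tau$ is $O(\e|W||u|_1)$. Using \eqref{ext1} and \eqref{PL1}, we obtain
\[
\e^2\int_\Sigma\mathcal L_W\tilde u\approx\e^2\int_\Sigma Au\approx\e^2\int_\Sigma A\hat u\approx\int\omega\wedge A\hat u=\int\omega\wedge i_Wd\hat u .
\]
The last equality uses $\omega\wedge E=0$ and $d\omega=0$. Finally, if $d\hat u=\omega\wedge\theta$, then $\omega\wedge i_Wd\hat u=\theta(W)\,dV=\langle d\hat u,d\phi\rangle\,dV$.
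\end{proof}

In the open case, let $\mathcal W$ be the $H^1$ closure of the sections with compact support in $\Sigma\cap U_1$. In the closed case, let $\mathcal W$ be the space of $H^1$ sections orthogonal to $\cH|_\Sigma$ in $L^2(\mu)$.

\begin{lem}\label{coer}
For $u\in\mathcal W$ we have $\int|u|_1^2\,d\mu\le C\int|Gu|^2d\mu$.
\end{lem}

\begin{proof}
Otherwise \eqref{garding} gives a sequence with $k\to\infty$, $\int|u|^2d\mu=1$, $\int|Gu|^2d\mu\to0$, and $\int|u|_1^2d\mu$ bounded. By \eqref{ext2}, a subsequence of the $\hat u$ converges weakly in $H^1(X)$ and strongly in $L^2(X)$ to some $u_\infty$. By \eqref{ext3} with $\psi=0$, the limit is nonzero. By Lemma \ref{hom}, $du_\infty=0$, so $u_\infty\in\cH$.

In the open case $u_\infty$ vanishes off $\overline{U_1}$, contradicting unique continuation. In the closed case, \eqref{ext3} with $\psi=u_\infty$ gives $0=\int\langle u,u_\infty\rangle d\mu\to2\int|u_\infty|^2dV$, again a contradiction.
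\end{proof}

We pass from mean-square to pointwise estimates by the compactness method of Avellaneda and Lin \cite{AL}. We use the following norms on $\Sigma$:
\[
\|F\|_0=\sup|F|+\e^{1/2}[F]_{1/2},\qquad \|V\|_1=\|V\|_0+\e\|\nabla V\|_0,\qquad \|F\|_*=\sup_w\frac{\int\langle F,w\rangle\,d\mu}{\int|w|_1\,d\mu}.
\]
The Hölder seminorm is taken on discs of radius $c\e$, and $w$ has compact support in $\Sigma\cap U_1$.

\begin{lem}\label{int}
Let $K\subset U_1$ be compact. Suppose that $G^*Gu=F$ on $\Sigma\cap U_1$. Then, on $\Sigma\cap K$,
\[
\|Gu\|_1\le C\e^{-1/4}\Bigl(\bigl(\textstyle\int_{U_1}|u|_1^2d\mu\bigr)^{1/2}+\|F\|_*\Bigr)+C\e\|F\|_0 .
\]
\end{lem}

\begin{proof}
For $x\in K$ put $\Phi(r)=\bigl(r^{-4}\int_{B(x,r)}|u|_1^2d\mu\bigr)^{1/2}$.

\smallskip\noindent
{\bf A Caccioppoli inequality.} Let $\psi$ be a smooth ambient section and $w=u-\psi$. Let $t\ge\e$ be small, and let $\zeta$ be a cutoff between $B(x,t)$ and $B(x,2t)$. Pointwise,
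\[
|G(\zeta w)|^2\le\langle Gw,G(\zeta^2w)\rangle+Ct^{-2}|w|^2 .
\]
The first term on the right has integral at most $(\|F\|_*+C\|\psi\|_{C^1})\int|\zeta^2w|_1d\mu$. Using \eqref{garding} and Young's inequality, we get
\begin{equation}\label{cacc}
\Phi(t)\le C\Bigl(\|F\|_*+\|\psi\|_{C^1}+t^{-3}\bigl(\textstyle\int_{B(x,2t)}|u-\psi|^2d\mu\bigr)^{1/2}\Bigr).
\end{equation}

\smallskip\noindent
{\bf One step.} We claim that there is $C_0\ge2$ with the following property. For each $\theta\in(0,1/12)$ there is $\kappa>0$ such that
\begin{equation}\label{step}
\Phi(\theta r)\le C_0\Phi(r)+\kappa^{-1}\|F\|_*\qquad\text{whenever }\e/\kappa\le r\le\kappa .
\end{equation}
Suppose that this fails for some $C_0$ and $\theta$. Since $\Phi(\theta r)\le\theta^{-2}\Phi(r)$, normalization gives a sequence with
\[
r\to0,\qquad \e/r\to0,\qquad \Phi(r)=1,\qquad \|F\|_*\to0,\qquad \Phi(\theta r)>C_0 .
\]
Use normal coordinates at $x$ and a smooth orthonormal frame of $E$ with bounded derivatives. Let $u_0$ be the mean of $\hat u$ on $B(x,r/2)$. By \eqref{ext2}, $|u_0|\le C$, and the functions $r^{-1}(\hat u(rz)-u_0)$ are bounded in $H^1(B_{1/2})$. Let $v$ be a subsequential limit, weak in $H^1$ and strong in $L^2$.

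Apply Lemma \ref{hom} to $\phi=r\phi_0(\cdot/r)$, with $\phi_0$ compactly supported in $B_{1/2}$. We get
\[
r^{-4}\int\langle d\hat u,d\phi\rangle\,dV=O(\|F\|_*+\e/r)\longrightarrow0 .
\]
In the limit, $\int\langle dv+\gamma,d\phi_0\rangle=0$ in flat space, where $\gamma$ is a constant $3$-form coming from the derivatives of the frame. The term with $\gamma$ integrates to zero. So $v$ is harmonic, and $|v(z)-v(0)|\le C|z|$ on $B_{1/4}$.

Let $\psi$ have the constant components $u_0+rv(0)$. By \eqref{ext3},
\[
\limsup r^{-6}\int_{B(x,2\theta r)}|u-\psi|^2d\mu\le C\theta^6 .
\]
Now \eqref{cacc} gives $\limsup\Phi(\theta r)\le C_1$, with $C_1$ independent of $\theta$ and $C_0$. This proves the claim with $C_0=C_1+2$.

\smallskip\noindent
{\bf Iteration.} Choose $\theta$ with $C_0\le\theta^{-1/4}$. Iterating \eqref{step} from $r=\kappa$ down to a radius comparable to $\e$, we obtain
\[
\Phi(\e)\le C\e^{-1/4}\bigl(\Phi(\kappa)+\|F\|_*\bigr).
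\]
On a disc of $\Sigma$ of radius $c\e$ around $x$, let $\psi$ have constant components and the same mean as $u$. Then $\|G\psi\|_1\le C\Phi(\e)$, and the root mean square of $u-\psi$ is at most $C\e\Phi(\e)$. In the rescaled metric, $\e^2G^*G$ is uniformly elliptic with uniformly smooth coefficients. The interior Schauder estimate for $u-\psi$ gives $\|Gu\|_1\le C(\Phi(\e)+\e\|F\|_0)$ on a smaller disc.
\end{proof}

\subsection{Proof of Proposition \ref{curves}}

{\bf The right inverse.} Let $\chi$ be a cutoff with support in $U_1$, equal to $1$ near $\overline{U_0}$. Let $K\subset U_1$ be a compact neighbourhood of $\supp\chi$. Let $\mathcal Y$ be the Banach space of Hölder sections of $E|_\Sigma$ supported in $\supp\chi$, with norm
\[
\|F\|_{\mathcal Y}=\|F\|_*+\e\|F\|_0 .
\]
By Lemma \ref{coer}, each $F\in\mathcal Y$ determines a unique $u\in\mathcal W$ with $\int\langle Gu,Gw\rangle d\mu=\int\langle F,w\rangle d\mu$ for all $w\in\mathcal W$. It satisfies $\int|u|_1^2d\mu\le C\|F\|_*^2$, and $G^*Gu=F-h$ on $\Sigma\cap U_1$. In the open case $h=0$. In the closed case $h\in\cH$; testing the equation on $h$ gives $\|h\|\le C\|F\|_*$ for any fixed norm on $\cH$. By Lemma \ref{int}, the linear map $\mathcal RF=Gu$ satisfies, on $\Sigma\cap K$,
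\begin{equation}\label{rinv}
G^*\mathcal RF=F-h,\qquad \|\mathcal RF\|_1\le C\e^{-1/4}\|F\|_{\mathcal Y}.
\end{equation}

\smallskip\noindent
{\bf The equation.} For a normal field $V$ on $\Sigma\cap K$ with $\|V\|_1\le c\e$, the map $f_V(x)=\exp_xV(x)$ is an embedding. Define a section $\cF(V)$ of $E|_\Sigma$ by
\[
\langle\cF(V),u\rangle\,dA=f_V^*\tilde u\qquad\text{for all }u .
\]
It vanishes exactly where the image of $f_V$ has a complex tangent plane.

We have $\cF(0)=\pi_E\tau$. For a test section $w$, put $u=\chi w$. By \eqref{basic}, \eqref{PL2} and \eqref{ext1},
\[
\int\langle\cF(0),u\rangle\,d\mu=\e^2\int_\Sigma\hat u+\int\langle\pi_E\tau,u-\hat u\rangle\,d\mu\le C\e^2\int|w|_1\,d\mu .
\]
Together with \eqref{basic}, this shows that
\begin{equation}\label{init}
\|\chi\cF(0)\|_{\mathcal Y}\le C\e^2 .
\end{equation}

For $u$ with compact support, Stokes' theorem gives
\begin{equation}\label{stokes}
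\int\langle\cF(V)-\cF(0),u\rangle\,dA=\int_0^1\!\!\int_\Sigma f_{tV}^*\bigl(i_{\partial_tf_{tV}}d\tilde u\bigr)\,dt .
\end{equation}
The $j$-th derivatives of the projection of the tubular neighbourhood onto $\Sigma$ are $O(\e^{1-j})$. Hence the right side of \eqref{stokes} has the form
\[
\int\bigl\langle\mathcal B(x,V/\e,\nabla V)V,\,(u,\nabla u)\bigr\rangle\,dA ,
\]
where $\mathcal B$ is bounded together with its derivatives in the last two arguments. Its linear part in $V$ is $\int\langle V,Gu\rangle\,dA$. We may therefore write $\cF(V)=\cF(0)+G^*V+\cQ(V)$, with $\cQ(0)=0$ and
\begin{equation}\label{quad}
\|\chi(\cQ(V)-\cQ(V'))\|_{\mathcal Y}\le C\e^{-1}\bigl(\|V\|_1+\|V'\|_1\bigr)\|V-V'\|_1 .
\end{equation}
The bound for $\|\cdot\|_*$ follows from the expression with $\mathcal B$. The bound for $\e\|\cdot\|_0$ holds because, in the rescaled metric, $\cF(V)$ is a uniformly smooth function of $(x,V/\e,\nabla V)$.

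\smallskip\noindent
{\bf The solution.} By \eqref{rinv}, \eqref{init} and \eqref{quad}, the map
\[
F\longmapsto-\chi\bigl(\cF(0)+\cQ(\mathcal RF)\bigr)
\]
preserves a ball of radius $C\e^2$ in $\mathcal Y$, and has Lipschitz constant $O(\e^{1/2})$ there. Let $F$ be its fixed point and $V=\mathcal RF$. Then $\|V\|_1\le C\e^{7/4}$, and $\cF(V)=-h$ wherever $\chi=1$.

It remains to show that $h=0$ in the closed case. The reason is cohomological, as in the theory of semiregularity. Let $h_V(x)$ be the parallel transport of $h(f_V(x))$ back to $x$, so that $|h_V-h|\le C\e\|h\|$. Since $h$ is closed and $\Sigma$ is dual to $k[\omega]$,
\[
0=\int\omega\wedge h=\e^2\int_\Sigma f_V^*h=-\int\langle h,h_V\rangle\,d\mu\le-(c-C\e)\|h\|^2 .
\]
Hence $h=0$.

In both cases $C_k=f_V(\Sigma\cap K)\cap U_0$ is a properly embedded $C^{1,1/2}$ surface whose tangent planes are positively oriented complex lines. By elliptic regularity it is a smooth $J$-holomorphic curve. Since $\|V\|_1=o(\e)$, the currents $\e^2[C_k]$ and $\e^2[\Sigma]$ have the same limit $\omega$ on $U_0$.\hfill$\Box$

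\section{Approximation of closed positive currents by $J$-holomorphic curves}

The approximation of closed positive $(1,1)$-currents by divisors is due to Lelong \cite{Lel} on pseudoconvex domains, and to Demailly \cite{De1} on Stein and projective manifolds, under suitable cohomological conditions. See also \cite{DS,Gu}. The following theorem needs no condition on $J$ or on the class of the current. As far as we know it is new even for non-algebraic complex surfaces.

\begin{theo}\label{main}
Let $(X,J)$ be a closed almost complex four-manifold. A current $T$ is a closed positive $(1,1)$-current if and only if there are compact $J$-curves $C_k$ and numbers $\lambda_k>0$ such that
\[
\lambda_k[C_k]\longrightarrow T\ \text{ weakly},\qquad \lambda_k\Len(\partial C_k)\longrightarrow0 .
\]
\end{theo}

\begin{proof}
Such a limit is positive, and it is closed by Stokes' theorem. The set of these limits is closed under weak limits of sequences. It is also a convex cone, as one sees by taking disjoint unions of copies of the curves. By Lemma \ref{split} it therefore suffices to approximate the residual current $R$. Let $m$ be its mass measure.

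Fix a small $\rho$. Take $Z$ and $\omega_Z$ from Proposition \ref{thin}, and $R_j$ from Corollary \ref{res}. For a suitable sequence $\delta_j\to0$, the forms $R_j+\delta_j\omega_Z$ are compatible symplectic forms on $U=X\setminus\overline{Z_{\rho/2}}$, and they converge there to $R$. By Proposition \ref{curves} and a diagonal argument, there are properly embedded curves $C_j$ in $U_0=X\setminus\overline{Z_{3\rho/4}}$ with $\lambda_j[C_j]\to R$ on $U_0$. In particular,
\begin{equation}\label{shell}
\limsup_j\lambda_j\Area\bigl(C_j\cap(\overline{Z_{2\rho}}\setminus Z_\rho)\bigr)\le m(Z_{3\rho})\le C\rho^2 .
\end{equation}

Choose a smooth $\psi:X\to[0,1]$ that equals $0$ on $Z_\rho$ and $1$ outside $Z_{2\rho}$, with $|d\psi|\le2/\rho$. By \eqref{shell}, the coarea formula and Sard's theorem, $\psi|_{C_j}$ has a regular value $t_j\in(0,1)$ such that the compact curves $C_j'=C_j\cap\{\psi\ge t_j\}$ satisfy
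\[
\limsup_j\lambda_j\Len(\partial C_j')\le2C\rho .
\]
We have $\lambda_j\psi[C_j]\to\psi R$. The mass of $\lambda_j([C_j']-\psi[C_j])$ has upper limit at most $C\rho^2$, by \eqref{shell}. The mass of $(1-\psi)R$ is also at most $C\rho^2$. The constant $C$ does not depend on $\rho$, so a diagonal argument with $\rho\to0$ finishes the proof.
\end{proof}

The boundaries cannot be omitted in general: a generic complex torus has Kähler forms but no closed curve. To say when they can, let $NS_\R(X,J)\subset H^2(X,\R)$ be the real span of the rational classes that annihilate $\cH$. By means of $\Pi$, these are exactly the rational classes having a representative of type $(1,1)$. Demailly's theorem then keeps its form.

\begin{theo}\label{closed}
Suppose that $J$ is compatible with a symplectic form $\omega_0$ of rational class. A closed positive $(1,1)$-current $T$ is a weak limit of currents $\lambda_k[C_k]$, with $\lambda_k>0$ and $C_k$ closed $J$-curves, if and only if $[T]\in NS_\R(X,J)$.
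\end{theo}

\begin{proof}
The class of a closed $J$-curve is rational and annihilates $\cH$, so the condition is necessary. Assume that it holds. By Lemma \ref{split}, $[R]\in NS_\R(X,J)$, and it suffices to approximate $R$. By Corollary \ref{res}, $R$ is the limit of compatible symplectic forms $R_j+\delta_j\omega_0$ with classes in $NS_\R(X,J)$. This space has a basis of rational classes represented by closed $(1,1)$-forms. So each of these forms is a smooth limit of compatible forms of rational class. Apply the closed case of Proposition \ref{curves}.
\end{proof}

\begin{coro}
Let $(X,\omega)$ be any closed symplectic four-manifold. For a generic $\omega$-compatible $J$, every closed positive $(1,1)$-current is a weak limit of positive multiples of closed $J$-curves. If $b_2^+(X)=1$, this holds for every $\omega$-compatible $J$.
\end{coro}

\begin{proof}
For generic compatible $J$ we have $\cH=0$ by \cite{TWZ}. If $b_2^+=1$, then $\cH=0$ because $\R\omega\oplus\cH$ consists of self-dual harmonic forms. In either case every class has a representative of type $(1,1)$. Hence $NS_\R(X,J)=H^2(X,\R)$, and $\omega$ can be perturbed to a compatible form of rational class.
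\end{proof}

A taming symplectic form bounds the area of a curve by homological data and the length of its boundary. This is its role in Gromov's theory \cite{Gr}. Sullivan \cite{Su} showed that the obstruction to such a form is an exact positive current. Theorem \ref{main} shows that this obstruction is always visible on curves. More generally, every strict linear inequality of this kind comes from Stokes' theorem.

\begin{theo}\label{iso}
Let $(X,J)$ be a closed almost complex four-manifold.

\smallskip\noindent
{\bf A)} Let $\beta_1,\dots,\beta_b$ be closed forms representing a basis of $H^2(X,\R)$. Then $J$ is tamed by a symplectic form if and only if there is $K>0$ such that every compact $J$-curve satisfies
\[
\Area(C)\le K\Bigl(\Len(\partial C)+\sum_i\Bigl|\int_C\beta_i\Bigr|\Bigr).
\]
{\bf B)} Let $\alpha$ be any smooth $2$-form. There is a $1$-form $\gamma$ such that $\alpha+d\gamma$ tames $J$ if and only if there are $c,K>0$ such that every compact $J$-curve satisfies
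\[
\int_C\alpha\ge c\Area(C)-K\Len(\partial C).
\]
\end{theo}

\begin{proof}
If $\sum a_i\beta_i+d\gamma$, respectively $\alpha+d\gamma$, tames $J$, the inequality follows from Stokes' theorem.

Conversely, the taming forms make up an open convex cone, invariant under the addition of sections of $E$. Suppose that it misses the space of closed forms in case A, or the affine space of forms $\alpha+d\gamma$ in case B. As in \cite{Su}, the Hahn--Banach theorem gives a nonzero closed positive $(1,1)$-current $T$. It satisfies $\langle T,\beta_i\rangle=0$ for all $i$ in case A, and $\langle T,\alpha\rangle\le0$ in case B.

Apply Theorem \ref{main} to $T$. Then $\lambda_k\Area(C_k)\to\langle T,\omega\rangle>0$ and $\lambda_k\Len(\partial C_k)\to0$. The normalized integrals of $\beta_i$ and $\alpha$ converge to their values on $T$. So the inequality fails for $C_k$ when $k$ is large.
\end{proof}

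\noindent{\bf Remark 1.} By the main theorem of \cite{OA}, a tamed structure on a closed four-manifold admits a compatible symplectic form. The inequality in A therefore also characterizes the almost complex structures that admit an almost Kähler metric. We have not used that theorem.

\smallskip\noindent
{\bf Remark 2.} An exact form cannot be symplectic on a closed manifold. Taking $\alpha=0$ in B, we find that every closed almost complex four-manifold contains compact $J$-curves with $\Len(\partial C)/\Area(C)$ arbitrarily small.

\smallskip\noindent
{\bf Remark 3.} Dimension four is used in the construction of $\Pi$, in \eqref{angle}, and in the fact that Donaldson's divisors are surfaces. We do not know whether Theorems \ref{main} and \ref{iso} hold in higher dimension, for currents of bidimension $(1,1)$.

\end{document}
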